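\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\def\eps{\varepsilon}
\def\d{{\rm d}}
\def\e{{\rm e}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\G{\mathcal{G}}
\def\U{\mathcal{U}}
\def\D{\mathcal{D}}
\def\OO{\mathcal{O}}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{kam}{KAM theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Maximal spectral projections on almost flat tori]{Logarithmic lower bounds for maximal spectral projections: Carleson's theorem fails on generic almost flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 42B25, 35P10; Secondary: 42C15, 58J50.}
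\keywords{Eigenfunction expansions, Carleson's theorem, Rademacher--Menshov theorem, localization}

\begin{document}

\begin{abstract}
Let $S_\lambda$ be the spectral partial sums of the Laplacian of a smooth metric on $\T^n$, $n\geq2$. We prove that, for a Baire generic metric near a flat one, there is a continuous function $f$ such that $S_\lambda f$ diverges almost everywhere. The function can be supported in any prescribed open set, so almost everywhere localization, which holds on the standard flat torus, fails as well. We also show that the Rademacher--Menshov factor $\log^2\lambda$ is the exact Weyl multiplier for eigenfunction expansions of smooth metrics.

The proof couples a wave running along a dense geodesic to many waves trapped in disjoint slabs. The coupling reproduces the discrete Hilbert transform inside a very short spectral interval.
\end{abstract}
\maketitle

\section{Introduction and main results}

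\subsection{Maximal spectral projections}
Let $g$ be a smooth Riemannian metric on $\T^n=\R^n/\Z^n$, and let $\{\phi_i\}$ be an orthonormal basis of eigenfunctions, $-\Delta_g\phi_i=\lambda_i^2\phi_i$. For $f\in L^2$, set
\[
S^g_\lambda f=\sum_{\lambda_i\leq\lambda}\la f,\phi_i\ra\phi_i,\qquad S^g_\star f=\sup_{\lambda\geq0}|S^g_\lambda f|.
\]
For the standard metric these are the spherical partial sums of the Fourier series of $f$. When $n=1$ every metric is flat, and $S^g_\lambda f\to f$ almost everywhere by Carleson's theorem \cite{Car}. We study the case $n\geq2$.

For any $N$ nested orthogonal projections on an $L^2$ space, the Rademacher--Menshov theorem gives
\begin{equation}\label{RM}
\Big\|\max_{j\leq N}|\Pi_jf|\Big\|_2\lesssim\log N\,\|f\|_2.
\end{equation}
Menshov showed that in this generality the logarithm is needed, even for bounds in measure; see \cite{Ole}. A basic question is when the geometry of the projections does better than \eqref{RM}.

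Projections onto $N$ half-planes through the origin, which give the maximal directional Hilbert transform, are a well studied case. The strong bound $\log N$ is attained \cite{Dem}, and the weak $L^2$ norm is always at least $c\sqrt{\log N}$ \cite{Kar}. Demeter and Di Plinio \cite{DDP} observed that Menshov's example rules out a soft improvement of \eqref{RM}. They used time-frequency analysis to reach the weak bound $\sqrt{\log N}(\log\log N)^6$ for a class of directions that includes the equispaced ones. On a single frequency annulus the weak bound has no loss, by Lacey and Li \cite{LL}. We refer to \cite{DPP} for a current survey, and to \cite{OAI} for the recently announced solution of Stein's problem on Lipschitz directions.

For the Laplacian in dimension $n\geq2$, the question is Lusin's problem for eigenfunction expansions; see the survey \cite{AIN}. Weyl's law and the Rademacher--Menshov theorem show that, for every smooth metric, $S^g_\lambda f\to f$ almost everywhere provided
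\begin{equation}\label{log2}
\sum_i\log^2(2+\lambda_i)\,|\la f,\phi_i\ra|^2<\infty.
\end{equation}
Results of this type are in \cite{Mea} for compact manifolds, in \cite{CS} for Fourier integrals, and in \cite{CDY} for general self-adjoint operators. In flat geometry there is also a localization principle: the spherical sums of $f\in L^2$ tend to zero almost everywhere off the support of $f$. This is due to Carbery and Soria \cite{CS} on $\R^n$ and to Ashurov \cite{Ash} on $\T^n$. The classical divergence results, such as those in \cite{AIN,KST}, concern $L^p$ with $p\neq2$. We know of no earlier example of a closed manifold on which the expansion of an $L^2$ function diverges on a set of positive measure.

\subsection{Notation}
The space $\G$ of smooth metrics on $\T^n$ carries the $C^\infty$ topology. Its open subsets are Baire spaces. Functions are complex valued, $|E|$ is Lebesgue measure, and $\nabla$, $\dv$ are the Euclidean operators in the coordinates being used. A \emph{weight} is a nondecreasing function $\Omega:[0,\infty)\to[1,\infty)$ with $\Omega(\lambda)=o(\log\lambda)$ as $\lambda\to\infty$. We put
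\[
\|f\|_{\Omega,g}^2=\sum_i\Omega(\lambda_i)^2|\la f,\phi_i\ra|^2 .
\]

\subsection{The main results}
Throughout, $n\geq2$. In Section \ref{geod} we define an open set $\U\subset\G$ that contains every metric with constant coefficients.

\begin{theorem}\label{main}
For every weight $\Omega$ there is a residual set $\mathcal R\subset\U$ with the following property. If $g\in\mathcal R$ and $U\subset\T^n$ is open and nonempty, then some continuous function $f$ supported in $U$ satisfies $\|f\|_{\Omega,g}<\infty$ and
\[
\limsup_{\lambda\to\infty}|S^g_\lambda f(x)|=\infty\qquad\text{for almost every }x\in\T^n.
\]
\end{theorem}

\begin{remark}
Theorem \ref{main} has three consequences.
\begin{enumerate}
\item Lusin's problem for Laplace eigenfunction expansions has a negative answer in every dimension $n\geq2$, even for continuous functions.
\item The localization principle of \cite{CS,Ash} is destroyed by arbitrarily small smooth perturbations of the metric.
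\item In \eqref{log2}, no nondecreasing function that is $o(\log^2\lambda)$ can replace $\log^2(2+\lambda)$ for all smooth metrics. Thus $\log^2\lambda$ is the exact Weyl multiplier for this class.
\end{enumerate}
\end{remark}

We deduce Theorem \ref{main} from a lower bound at a single frequency. It says that \eqref{RM} cannot be improved to $o(\log N)$ on any open subset of $\U$, even for bounded functions and in measure.

\begin{theorem}\label{finite}
Let $\Omega$ be a weight, $U\subset\T^n$ a nonempty open set, and $\nu$ an absolutely continuous probability measure on $\T^n$. The metrics $g$ for which there are $L\geq3$ and $f\in C^\infty_c(U)$ with
\begin{equation}\label{bad}
\|f\|_\infty+L^{-1}\|\nabla f\|_\infty\leq1,\qquad \nu\big\{S^g_\star f>\Omega(L)\big\}>\tfrac17
\end{equation}
are dense in $\U$.
\end{theorem}

\subsection{The methods and the plan of the paper}
Section 2 derives Theorem \ref{main} from Theorem \ref{finite} by two category arguments.

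Section 3 studies a matrix in which one state is coupled to $M$ equally spaced levels. This is the model of Fano and of Bixon and Jortner \cite{Fano,BJ}. Its eigenvectors form a Hilbert matrix, and the resulting growth $\log M$ is the mechanism of Menshov's example.

The rest of the paper embeds this matrix in the spectrum of a Laplacian. In Section 4 we arrange, using the KAM theorem, that the torus carries one foliation by closed geodesics and another by dense geodesics. In Section 5 a small change of the metric traps $M$ waves of frequency $L$ in disjoint slabs made of closed geodesics. We also construct a wave along the dense geodesics and tune it to the same energy. In Section 6 a second, much smaller, change couples this wave to the trapped ones. The partial sums of the transversal wave then have size $\log M$ on a fixed proportion of the torus, and $M$ can be any subpolynomial function of $L$.

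The idea of realizing a prescribed matrix in the spectrum of a Laplacian is due to Colin de Verdi\`ere \cite{CdV2}, who worked at the bottom of the spectrum. Quasimodes on invariant tori go back to Lazutkin and Colin de Verdi\`ere \cite{Laz,CdV1}; we prove the version we need.

\section{Proof of Theorem \ref{main}}

We assume Theorem \ref{finite}. Given a weight $\Omega$, let
\[
\Omega^*(L)=\sup_{\lambda>0}\Omega(\lambda)\min\{1,L/\lambda\},\qquad L\geq1,
\]
and let $\Omega^*(L)=\Omega^*(1)$ for $L<1$. Since $(\log\lambda)/\lambda$ decreases for $\lambda\geq3$, the function $\Omega^*$ is again a weight. From $\Omega(\lambda)\leq\Omega^*(L)(1+\lambda/L)$ we get
\begin{equation}\label{wnorm}
\|f\|_\infty+\|f\|_{\Omega,g}\leq C_g\,\Omega^*(L)\big(\|f\|_\infty+L^{-1}\|\nabla f\|_\infty\big).
\end{equation}

\subsection{The residual set of metrics}
Let $\mathcal B$ be the family of balls with rational center and rational radius less than $1/2$. For $U,D\in\mathcal B$ and an integer $K\geq1$, let $\U(U,D,K)$ consist of those $g\in\U$ for which \eqref{bad} holds for some $L\geq 3$ and $f\in C_c^\infty(U)$, with the weight $K\Omega^*$ and with $\nu$ the normalized Lebesgue measure on $D$. This set is dense in $\U$ by Theorem \ref{finite}.

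It is also open. If \eqref{bad} holds, it still holds when $S^g_\star f$ is replaced by a maximum over finitely many $\lambda$, and these can be chosen different from all the $\lambda_i$. For such $\lambda$, the map $g'\mapsto S^{g'}_\lambda f\in L^2$ is continuous at $g$, because the resolvent of the Laplacian depends continuously on the metric. The strict inequalities in \eqref{bad} are stable under convergence in measure.

We let $\mathcal R$ be the intersection of the countably many sets $\U(U,D,K)$.

\subsection{The divergent function}
Fix $g\in\mathcal R$. It suffices to find $f$ supported in the closure of a given $U\in\mathcal B$. Let $\mathcal X$ be the completion of $C^\infty_c(U)$ in the norm $\|f\|_\infty+\|f\|_{\Omega,g}$. Its elements are continuous functions supported in $\overline U$. Define
\[
\mathcal X(D,K)=\big\{f\in\mathcal X:\ |D\cap\{S^g_\star f>K\}|>\tfrac17|D|\big\}.
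\]
This set is open, since each $S^g_\lambda$ is bounded on $L^2$.

To see that it is dense, let $f_0\in C^\infty_c(U)$ and $\eps>0$. The expansion of $f_0$ converges absolutely and uniformly, so $S^g_\star f_0$ is bounded. Choose $K'$ with $\eps K'>K+\|S^g_\star f_0\|_\infty$, and take $L$, $f$ from the definition of $\U(U,D,K')$. Then $f_0+\eps f/\Omega^*(L)$ belongs to $\mathcal X(D,K)$. By \eqref{wnorm}, it is within $C_g\eps$ of $f_0$.

By Baire's theorem some $f$ lies in every $\mathcal X(D,K)$. For each $K$, the set $\{S^g_\star f>K\}$ then occupies at least one seventh of every small ball. It has full measure by the Lebesgue density theorem. Hence $S^g_\star f=\infty$ almost everywhere, and Theorem \ref{main} follows. \qed

\section{A finite dimensional model}

Let $M$ be a large integer, let $\frac1{2M}\leq m\leq\frac1M$, and put $x_k=k/M$ for $1\leq k\leq M$. We call $k$ \emph{central} if $\frac14\leq x_k\leq\frac34$. Equip $\mathbb C^{M+1}$ with the norm $\|u\|^2=|u_0|^2+m\sum_{k\geq1}|u_k|^2$, and define
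\begin{equation}\label{Lambda}
(\Lambda u)_0=-m\sum_{k\geq1}u_k,\qquad(\Lambda u)_k=x_ku_k-u_0\quad(k\geq1).
\end{equation}
The operator $\Lambda$ is self-adjoint and has norm at most $2$. Let $\delta_0=(1,0,\dots,0)$.

\begin{lemma}\label{model}
The eigenvalues of $\Lambda$ satisfy $\mu_0<x_1<\mu_1<\dots<x_M<\mu_M$. Let $\delta_0=\sum_{j=0}^Mu^j$, where $\Lambda u^j=\mu_ju^j$. For every central $k$,
\[
\min_j|\mu_j-x_k|\gtrsim\frac1M,\qquad0\leq\sum_{j<k}u^j_0\leq1,\qquad\sum_{j<k}u^j_k\gtrsim\log M,
\]
with absolute constants.
\end{lemma}

\begin{proof}
Let $F(\mu)=m\sum_k(x_k-\mu)^{-1}$. On each of the $M+1$ components of $\R\setminus\{x_1,\dots,x_M\}$, the function $F(\mu)+\mu$ increases from $-\infty$ to $\infty$. Let $\mu_j$ be its zeros. The vector $\psi^j$ with $\psi^j_0=1$ and $\psi^j_k=(x_k-\mu_j)^{-1}$ satisfies $\Lambda\psi^j=\mu_j\psi^j$ and $\|\psi^j\|^2=1+F'(\mu_j)$. These are all the eigenvectors, up to scalars. Therefore
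\[
u^j=c_j\psi^j,\qquad c_j=\frac1{1+F'(\mu_j)}>0,\qquad\sum_jc_j=1.
\]

Suppose that $\frac18\leq\mu_j\leq\frac78$, and write $\mu_j=x_i+s/M$ with $|s|\leq\frac12$. For $r\geq1$,
\[
\frac1{x_{i+r}-\mu_j}+\frac1{x_{i-r}-\mu_j}=\frac{2sM}{r^2-s^2}.
\]
The poles that cannot be paired in this way are at distance $\gtrsim1$ from $\mu_j$. So the terms with $k\neq i$ contribute $O(1)$ to $F(\mu_j)$. Since $F(\mu_j)=-\mu_j$, it follows that $|x_i-\mu_j|\gtrsim m$. This proves the first assertion. It also gives $F'(\mu_j)\lesssim M$, and so $c_j\gtrsim1/M$.

Finally, let $k$ be central. For $j<k$ the number $u^j_k=c_j/(x_k-\mu_j)$ is positive. For $M/8\leq j<k$ it is $\gtrsim1/(k-j)$. Summing in $j$ completes the proof.
\end{proof}

\section{Two families of geodesics}\label{geod}

\subsection{The set $\U$}
A vector $v\in\R^n$ is \emph{Diophantine} if $|\xi\cdot v|\geq c|\xi|^{-\tau}$ for some $c,\tau>0$ and all $\xi\in\Z^n\setminus\{0\}$.

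\begin{definition}
A \emph{straightening} of $g$ is a triple $(\theta,a,v)$, where $\theta$ is a diffeomorphism of $\T^n$ and $a,v\in\R^n$, such that in the coordinates $\theta$ the inverse matrix $G=(g^{ij})$ satisfies
\begin{equation}\label{straight}
Ga=v\quad\text{at every point},\qquad a\cdot v=1.
\end{equation}
It is \emph{Diophantine} if $v$ is. It is \emph{periodic} if $a\in\mathbb Q^n$ and $v$ is a multiple of an integer vector. We let $\U$ be the interior of the set of metrics that have a Diophantine straightening.
\end{definition}

Condition \eqref{straight} says that $a\cdot\theta$ locally solves the eikonal equation and has gradient $v$. The lines $\theta+tv$ are therefore unit speed geodesics. Note that $\U$ is invariant under diffeomorphisms.

We use the theorem of Kolmogorov, Arnold and Moser for the Lagrangian $\frac12g_x(\dot x,\dot x)$, in the following form; see \cite{SZ,Sal}.

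\begin{kam}
Let $g_0$ have constant coefficients and let $v$ be Diophantine. For every smooth metric $g$ in some $C^\infty$ neighborhood of $g_0$, there is a smooth diffeomorphism $\theta$ of $\T^n$ such that, in the coordinates $\theta$, every curve $t\mapsto\theta+tv$ is a geodesic of $g$.
\end{kam}

\begin{lemma}\label{two}
The set $\U$ contains all metrics with constant coefficients. The metrics that have both a periodic and a Diophantine straightening are dense in $\U$.
\end{lemma}

\begin{proof}
Let $g$ and $\theta$ be as in the KAM theorem. The speed $g(v,v)$ is constant along a dense line, hence constant, and we rescale $v$ to make it $1$. The geodesic equation now reads
\[
\partial_v(g_{ij}v^j)=\tfrac12\partial_i(g_{jk}v^jv^k)=0.
\]
So $a_i=g_{ij}v^j$ is constant too, and \eqref{straight} holds. This proves the first claim.

Next let $g\in\U$ have the straightening $(\theta,a,v)$. Choose $a'\in\mathbb Q^n$ near $a$, and a multiple $v'$ of an integer vector near $v$, with $a'\cdot v'=1$. Define a constant matrix $A$ by
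\[
Av'=v,\qquad Ay=y-(a\cdot y)v\quad\text{if }a'\cdot y=0.
\]
Then $A^Ta=a'$, and $A$ tends to the identity as $(a',v')\to(a,v)$. The matrix function $A^{-1}G(\theta)(A^T)^{-1}$ maps $a'$ to $v'$. It defines a metric close to $g$ with a periodic straightening. This metric lies in the open set $\U$, so it also has a Diophantine straightening.
\end{proof}

\subsection{The setting for Theorem \ref{finite}}
From now on we fix a metric with a periodic straightening $(\theta,a,v)$ and a Diophantine straightening $(\theta',a_0,v_0)$. By Lemma \ref{two}, it suffices to approximate this metric by ones satisfying \eqref{bad}. We work in the coordinates $\theta$, where the inverse metric is $G$, and $\|\cdot\|_2$ refers to $\d\theta$. Define
\[
\alpha=a_0\cdot\d\theta',\qquad X=G\alpha,\qquad\rho^2\,\d\theta=\d\theta',\qquad\la b\ra=\int b\rho^2\,\d\theta,\qquad\gamma=\alpha(v),
\]
with $\rho>0$. In the coordinates $\theta'$, the vector field $X$ is the constant $v_0$. Hence
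\begin{equation}\label{div}
\alpha(X)=1,\qquad\dv(\rho^2X)=0.
\end{equation}
By Fourier series in $\theta'$, if $\la b\ra=0$ there is a unique solution $u=X^{-1}b$ of $Xu=b$, $\la u\ra=0$. It satisfies
\begin{equation}\label{coh}
\|X^{-1}b\|_{C^q}\leq C_q\|b\|_{C^{q+q_0}}
\end{equation}
for a fixed $q_0$ and all $q$.

The function $\gamma$ is the scalar product of the unit vectors $X$ and $v$. They are nowhere parallel, since a geodesic cannot be both closed and dense. Thus
\begin{equation}\label{trans}
\max|\gamma|<1.
\end{equation}

For any inverse metric $H$, let $J_H=(\det H)^{-1/2}$. Multiplication by $J_H^{1/2}$ is a unitary map onto $L^2(\d\theta)$. It turns the nonnegative Laplacian of this metric into
\begin{equation}\label{PH}
\begin{gathered}
P_H=-\dv(H\nabla\,\cdot\,)+V_H,\\
V_H=\tfrac12\dv(H\nabla\log J_H)+\tfrac14H(\nabla\log J_H,\nabla\log J_H).
\end{gathered}
\end{equation}
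If $|e|=1$ and $\d e=i\,\Xi\,e$ for a real one-form $\Xi$, then
\begin{equation}\label{conj}
\bar e\,P_H(be)=H(\Xi,\Xi)\,b-i\big(2H\Xi\cdot\nabla b+b\dv(H\Xi)\big)+P_Hb.
\end{equation}

\section{Trapped and transversal waves}

\subsection{Parameters}
Put $\eta=1/n$. Choose an integer $q_1\geq1$ with $q_1a\in\Z^n$, and apply Dirichlet's approximation theorem to $q_1a_0$. We obtain a sequence of $L\to\infty$ such that $La\in2\pi\Z^n$ and $|\xi-La_0|\lesssim L^{-\eta}$ for some $\xi\in2\pi\Z^n$. We only use these $L$, taken large. Set
\[
e_1=\e^{iLa\cdot\theta},\qquad e_0=\e^{i\xi\cdot\theta'}.
\]
Then $\d e_0=i(L\alpha+\beta)e_0$, where $\beta$ and all its derivatives are $\lesssim L^{-\eta}$.

Fix an integer $N\geq1$; our metrics will converge to the given one in $C^N$. Let
\[
\kappa=L^{-N},\qquad M=\Big\lfloor\exp\sqrt{\Omega(L)\log L}\Big\rfloor.
\]
Since $\Omega$ is a weight,
\begin{equation}\label{M}
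M=L^{o(1)},\qquad\frac{\log M}{\Omega(L)}\to\infty.
\end{equation}

We write $b=\OO(L^s)$ if $\|b\|_{C^q}\leq C_{q,\eps}L^{s+\eps}$ for all $q$ and all $\eps>0$. We write $b=O(L^{s+})$ if this is only claimed for $q=0$. Constants may depend on $G$, on the straightenings, and on $N$, $\Omega$, $U$. They never depend on $L$, or on the parameters $k$, $t$, $y_0$ below.

\subsection{The slabs}
Choose $p\in\Z^n\setminus\{0\}$ with $p\cdot v=0$, and let $y=p\cdot\theta+y_0\in\R/\Z$. The function $y$ is uniformly distributed and constant along the closed geodesics. The torus splits into $M$ \emph{slabs} $\{i/M\leq y<(i+1)/M\}$. The \emph{core} of a slab is its middle half.

Averaging in $y_0$, we can choose $y_0$ so that the cores have total $\nu$-measure at least $1/2$. We number the slabs by $k=1,\dots,M$, giving the central indices to the cores of largest $\nu$-measure. There are at least $M/3$ central indices, so
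\begin{equation}\label{cores}
\nu\big(\text{union of the central cores}\big)\geq\tfrac16.
\end{equation}

Fix a smooth $1$-periodic function $0\leq\sigma\leq1$ that vanishes on $[\frac14,\frac34]$ and equals $1$ on $[-\frac18,\frac18]$. Let
\[
w=\exp\big(-(\log L)^2\sigma(My)\big).
\]
By \eqref{M}, both $w$ and $\log w$ are $\OO(1)$. We have $w=1$ on the cores. On the \emph{walls} $\{\operatorname{dist}(My,\Z)\leq\frac18\}$, the function $w$ is constant and smaller than every power of $1/L$.

Fix $\chi\in C_c^\infty(0,1)$ with $0\leq\chi\leq1$ and $\chi=1$ on $[\frac18,\frac78]$. If slab $k$ is $\{i/M\leq y<(i+1)/M\}$, let $\chi_k=\chi(My-i)$ there and $\chi_k=0$ elsewhere. The number
\begin{equation}\label{m}
m=\int\chi_kw^2\,\d\theta
\end{equation}
does not depend on $k$, and $\frac1{2M}\leq m\leq\frac1M$. We use this $m$ in \eqref{Lambda}.

\subsection{The trapped waves}
We first change the metric in the direction $v$, so that each slab carries a quasimode of prescribed energy.

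\begin{lemma}\label{trapped}
For $|t|\leq L^{1-\eta/2}$ there is a real function $z_t=tL^{-2}+\OO(L^{-2})$, depending continuously on $t$ in $C^\infty$, with the following property. Let
\[
G_t=G+z_t\,v\otimes v,\qquad P_t=P_{G_t},\qquad\Psi_k=\chi_kw\,(1+z_t)^{-1/2}e_1.
\]
Then
\[
(P_t-L^2-t-\kappa x_k)\Psi_k=O(L^{-N-1+}),\qquad1\leq k\leq M.
\]
\end{lemma}

\begin{proof}
For a real function $z=\OO(L^{-1})$, put $H=G+z\,v\otimes v$ and $R=w(1+z)^{-1/2}$. By \eqref{straight}, $Ha=(1+z)v$ and $H(a,a)=1+z$. Also $\partial_v\big((1+z)R^2\big)=\partial_v(w^2)=0$. So the imaginary term of \eqref{conj} vanishes, and
\[
P_H(Re_1)=\big(L^2+L^2z+\mathcal N(z)\big)Re_1,
\]
where
\[
\mathcal N(z)=-\dv(H\nabla\log R)-H(\nabla\log R,\nabla\log R)+V_H.
\]
This expression is a smooth function of $\theta$ and of the derivatives of $z$ of order at most two, and a polynomial in the derivatives of $\log w$. Hence $\mathcal N(z)=\OO(1)$. Moreover, if $z,z'=\OO(L^{-1})$ and $z-z'=\OO(L^{-s})$, then $\mathcal N(z)-\mathcal N(z')=\OO(L^{-s})$.

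Let $Y=\sum_kx_k\chi_k$, and define
\[
z^0=0,\qquad z^{r+1}=L^{-2}\big(t+\kappa Y-\mathcal N(z^r)\big).
\]
By induction, $z^{r+1}-z^r=\OO(L^{-1-2r})$. Take $z_t=z^{N+1}$. It has the stated form, and
\[
L^2z_t+\mathcal N(z_t)-t-\kappa Y=L^2(z^{N+1}-z^{N+2})=\OO(L^{-N-1}).
\]
With $R$ formed from $z_t$, this gives $(P_t-L^2-t-\kappa Y)(Re_1)=O(L^{-N-1+})$. Now multiply by $\chi_k$. The commutator $[P_t,\chi_k]$ and the function $(Y-x_k)\chi_k$ are supported in the walls. There $Re_1$ and its gradient are smaller than every power of $1/L$, and the lemma follows.
\end{proof}

\subsection{The transversal wave}
Changing $t$ moves the energy of the trapped waves at unit rate. By \eqref{trans}, it moves the energy of a wave along $X$ more slowly. We use this to make the energies agree.

\begin{lemma}\label{hub}
There are $|t|\leq L^{1-\eta/2}$ and a function $u=1+\OO(L^{-\eta/2})$ such that $\Psi_0=u\rho e_0$ satisfies
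\[
(P_t-L^2-t)\Psi_0=O(L^{-N-1+}).
\]
\end{lemma}

\begin{proof}
Apply \eqref{conj} with $\Xi=L\alpha+\beta$. We have
\[
G_t(\Xi,\Xi)=L^2+t\gamma^2+\OO(L^{1-\eta}),\qquad G_t\Xi=LX+\OO(1).
\]
Together with \eqref{div}, this gives
\begin{equation}\label{transport}
P_t(u\rho e_0)=\rho e_0\,\big(L^2-2iLX+\D_t\big)u,\qquad\D_t=t\gamma^2+\D_t',
\end{equation}
where $\D'_t$ is a second order differential operator with coefficients $\OO(L^{1-\eta})$. In particular, the coefficients of $\D_t$ are $\OO(L^{1-\eta/2})$.

Starting from $u_0=1$, define
\[
s_r=\la\D_tu_r\ra,\qquad u_{r+1}=1+\frac1{2iL}X^{-1}(\D_t-s_r)u_r.
\]
This makes sense because $\la u_r\ra=1$, so that $(\D_t-s_r)u_r$ has mean zero. For $r\geq1$,
\[
u_{r+1}-u_r=\frac1{2iL}X^{-1}\big[(\D_t-s_r)(u_r-u_{r-1})-(s_r-s_{r-1})u_{r-1}\big].
\]
By \eqref{coh} and induction, $u_{r+1}-u_r=\OO(L^{-(r+1)\eta/2})$ for all $r\geq0$. Consequently
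\[
(-2iLX+\D_t-s_r)u_r=2iLX(u_{r+1}-u_r)=\OO(L^{-N-1})
\]
for a sufficiently large fixed $r$.

Take $u=u_r$ and $s(t)=\operatorname{Re}s_r$. The operator $P_t$ is self-adjoint and $\|u\rho e_0\|_2\to1$. Pairing the last equation with $u\rho^2$ therefore shows that $\operatorname{Im}s_r=O(L^{-N-1+})$. Thus
\[
(P_t-L^2-s(t))\Psi_0=O(L^{-N-1+}).
\]
The function $s(t)$ is continuous, and
\[
s(t)=t\la\gamma^2\ra+O(L^{1-\eta+}).
\]
Since $\la\gamma^2\ra<1$ by \eqref{trans}, the difference $s(t)-t$ has opposite signs at $t=\pm L^{1-\eta/2}$. We choose $t$ with $s(t)=t$.
\end{proof}

We keep this value of $t$ for the rest of the paper, and write $E=L^2+t$.

\section{Resonant coupling: Proof of Theorem \ref{finite}}

\subsection{The final metric}
The symmetric tensor
\[
B_0=\tfrac12(X\otimes v+v\otimes X)-\tfrac\gamma nG
\]
satisfies $\operatorname{tr}(G^{-1}B_0)=0$ and $B_0(\alpha,a)=\frac12(1+\gamma^2)-\frac1n\gamma^2\geq\frac12$. Let $B=B_0/B_0(\alpha,a)$, and define
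\begin{equation}\label{final}
G'=G_t+\kappa L^{-2}hB,\qquad h=-w\rho^{-1}(e_1\bar e_0+\bar e_1e_0),\qquad P=P_{G'}.
\end{equation}
The function $h$ is real, and its derivatives of order $q$ are $O(L^{q+})$. Therefore
\begin{equation}\label{close}
\|G'-G\|_{C^N}=O(L^{-1+}).
\end{equation}

We call a function $r$ \emph{nonresonant} if
\[
r=(P-E)r'+r'',\qquad\|r'\|_2+\|r''\|_2\lesssim L^{-\eta/4},
\]
with $r'$ smooth. For $u\in\mathbb C^{M+1}$, write $\Psi[u]=\sum_{k=0}^Mu_k\Psi_k$. The next two results show that $P-E$ acts on these functions as $\kappa\Lambda$, up to harmless errors.

\begin{lemma}\label{nonres}
Let $b=\OO(1)$. The functions $b\,e_0^2\bar e_1$ and $b\,e_1^2\bar e_0$ are nonresonant. So is $b\rho e_0-\la b\ra\Psi_0$.
\end{lemma}

\begin{proposition}\label{couple}
If $\|u\|\leq1$, then
\[
(P-E)\Psi[u]=\kappa\Psi[\Lambda u]+\kappa Mr
\]
with $r$ nonresonant.
\end{proposition}

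We prove them after deriving the theorem.

\subsection{Conclusion of the proof of Theorem \ref{finite}}
Let $u^j$ and $\mu_j$ be as in Lemma \ref{model}, so that $\|u^j\|\leq1$ and $\Psi_0=\sum_j\Psi[u^j]$. Apply Proposition \ref{couple} to $u^j$. Write the resulting error as $r=(P-E)r'+r''$, and put $\Phi_j=\Psi[u^j]-\kappa Mr'$. Then
\begin{equation}\label{quasi}
\|\Phi_j-\Psi[u^j]\|_2\lesssim ML^{-\eta/4},\qquad\|(P-E-\kappa\mu_j)\Phi_j\|_2\lesssim\kappa ML^{-\eta/4}.
\end{equation}

For central $k$, let $\Pi_k$ be the spectral projection of $P$ on $(E-1,E+\kappa x_k]$. By Lemma \ref{model}, the number $E+\kappa\mu_j$ is at distance $\gtrsim\kappa/M$ from both endpoints, and it belongs to the interval exactly when $j<k$. The spectral theorem and \eqref{quasi} give
\[
\big\|\Pi_k\Phi_j-\mathbf 1_{\{j<k\}}\Phi_j\big\|_2\lesssim M^2L^{-\eta/4}.
\]
Summing in $j$, we obtain
\begin{equation}\label{partial}
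\Big\|\Pi_k\Psi_0-\Psi\Big[\sum_{j<k}u^j\Big]\Big\|_2\lesssim M^3L^{-\eta/4}.
\end{equation}

Fix $\zeta\in C_c^\infty(U)$ with $\la\zeta\ra=1$, and let $F=\zeta\rho e_0$. By Lemma \ref{nonres}, $F-\Psi_0$ is nonresonant. Since $\|\Pi_k(P-E)\|\leq1$, we get $\|\Pi_k(F-\Psi_0)\|_2\lesssim L^{-\eta/4}$. So \eqref{partial} also holds with $F$ in place of $\Psi_0$.

On the core of slab $k$ we have $\Psi[u]=u_0\Psi_0+u_k\Psi_k$, with $|\Psi_0|\lesssim1$ and $|\Psi_k|\geq\frac12$. By Lemma \ref{model} and Chebyshev's inequality, there is a set $Z$ with $|Z|\lesssim M^7L^{-\eta/2}$ such that, for every central $k$,
\[
|\Pi_kF|\gtrsim\log M\qquad\text{on the core of slab }k,\text{ outside }Z.
\]
By \eqref{M}, $|Z|\to0$. Hence $\nu(Z)\to0$, and \eqref{cores} shows that $\max_k|\Pi_kF|\gtrsim\log M$ on a set of $\nu$-measure greater than $1/7$.

Let $g'$ be the metric with inverse $G'$, and let $f=cJ_{G'}^{-1/2}F$. This function belongs to $C^\infty_c(U)$. For a small constant $c>0$ it satisfies the first condition in \eqref{bad}, in the original coordinates. By the unitary equivalence preceding \eqref{PH},
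\[
S^{g'}_{\sqrt{E+\kappa x_k}}f-S^{g'}_{\sqrt{E-1}}f=cJ_{G'}^{-1/2}\,\Pi_kF.
\]
Thus $S^{g'}_\star f\gtrsim\log M$ on the set just found. By \eqref{M}, the second condition in \eqref{bad} holds for large $L$. Finally, $N$ was arbitrary, so \eqref{close} shows that $g'$ can be placed in any $C^\infty$ neighborhood of the given metric. \qed

\subsection{Proofs of Lemma \ref{nonres} and Proposition \ref{couple}}
We first claim that
\begin{equation}\label{split}
P=P_t+\kappa Q+\kappa V',\qquad Q=-L^{-2}\dv(hB\nabla\,\cdot\,),
\end{equation}
where $V'$ is multiplication by a function that is $O(L^{-1+})$. By \eqref{PH}, $\kappa V'=V_{G'}-V_{G_t}$.

To estimate it, note that $\operatorname{tr}(G_t^{-1}B)=\OO(L^{-1})$, because $\operatorname{tr}(G^{-1}B)=0$. Expanding the determinant, we find that the derivatives of order $q\leq2$ of $\log J_{G'}-\log J_{G_t}$ are $\kappa\,O(L^{q-3+})$. The formula for $V_H$ contains two derivatives of $\log J_H$ but only one other derivative of $H$. Since $G'-G_t$ and its gradient are $\kappa\,O(L^{-1+})$, the claim follows.

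In particular, if $b=\OO(1)$ and $e$ is a fixed monomial in $e_0,e_1,\bar e_0,\bar e_1$, then
\begin{equation}\label{small}
(P-P_t)(be)=\kappa\,O(L^{0+}).
\end{equation}

\begin{proof}[Proof of Lemma \ref{nonres}]
Let $e$ be $e_0^2\bar e_1$ or $e_1^2\bar e_0$. Then $\d e=i\,\Xi\,e$, where $\Xi$ equals $L(2\alpha-a)$ or $L(2a-\alpha)$ up to $\OO(1)$. In both cases
\[
G_t(\Xi,\Xi)-E=4L^2(1-\gamma)+\OO(L).
\]
By \eqref{trans} we may set $r'=be/(4L^2(1-\gamma))$. Then \eqref{conj} and \eqref{small} give $(P-E)r'=be+O(L^{-1+})$. So $be$ is nonresonant.

For the last assertion, note that $\Psi_0-\rho e_0=O(L^{-\eta/2+})$. We may therefore subtract a constant from $b$ and assume that $\la b\ra=0$. Let
\[
r'=\frac i{2L}\,(X^{-1}b)\,\rho e_0.
\]
By \eqref{transport} and \eqref{coh},
\[
(P_t-E)r'=\rho e_0\Big(b+\frac i{2L}(\D_t-t)X^{-1}b\Big)=b\rho e_0+O(L^{-\eta/2+}).
\]
By \eqref{small}, the same holds with $P$ in place of $P_t$. Since $r'=O(L^{-1+})$, the proof is complete.
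\end{proof}

\begin{proof}[Proof of Proposition \ref{couple}]
We write $\equiv$ for equality up to a nonresonant function. Let $b=\OO(1)$. In $Q(be_0)$, all terms are $O(L^{-1+})$ except those in which both derivatives fall on the exponentials. By \eqref{final},
\[
Q(be_0)=-w\rho^{-1}b\,\big(B(\alpha,a)\,e_1+B(\alpha,2\alpha-a)\,e_0^2\bar e_1\big)+O(L^{-1+}).
\]
The same formula holds with $(e_0,\alpha)$ and $(e_1,a)$ interchanged. Since $B(\alpha,a)=1$, Lemma \ref{nonres} gives
\[
Q(be_0)\equiv-w\rho^{-1}b\,e_1,\qquad Q(be_1)\equiv-w\rho^{-1}b\,e_0.
\]

Apply the first relation to $\Psi_0$. Since $\sum_{k\geq1}\chi_k=1$ off the walls and $z_t=\OO(L^{-1})$, we get
\[
Q\Psi_0\equiv-we_1\equiv-\sum_{k\geq1}\Psi_k.
\]
Apply the second relation to $\Psi_k$. By the last part of Lemma \ref{nonres} and \eqref{m},
\[
Q\Psi_k\equiv-(\chi_kw^2\rho^{-2})\,\rho e_0\equiv-\la\chi_kw^2\rho^{-2}\ra\Psi_0=-m\Psi_0.
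\]
Combining these with \eqref{split} and Lemmas \ref{trapped} and \ref{hub}, we arrive at
\[
\kappa^{-1}(P-E)\Psi_0\equiv-\sum_{k\geq1}\Psi_k,\qquad\kappa^{-1}(P-E)\Psi_k\equiv x_k\Psi_k-m\Psi_0.
\]
The right hand sides are $\Psi[\Lambda u]$ for the coordinate vectors $u$, by \eqref{Lambda}. The proposition follows by linearity, because $\|u\|\leq1$ implies $\sum_k|u_k|\lesssim M$.
\end{proof}

\section{Final remarks}

Theorem \ref{main} does not decide almost everywhere convergence of spherical sums for the flat metric itself. That metric is not in $\mathcal R$, by the localization theorem of \cite{Ash}. What the theorem does show is that a positive answer for the flat torus cannot follow from an argument that is stable under smooth perturbations of the metric. The same is true of any improvement of \eqref{log2} to $o(\log^2\lambda)$. In the directional problem of \cite{DDP}, geometry improves on \eqref{RM}; smoothness and closeness to a flat metric give no such improvement here.

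The residual set $\mathcal R$ depends on $\Omega$, because $M$ must be subpolynomial in $L$ for the walls to be small in $C^\infty$. We do not know whether a single smooth metric works for all weights. We also do not know whether divergence is typical in a measure theoretic sense.

Finally, the construction needs invariant tori in order to trap waves on sets of positive measure. It gives no information on negatively curved manifolds.

\end{document}
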